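\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\EE}{{\mathbb E}}
\begin{document}
\title{How many vertices are needed to hit\\ all maximum independent sets?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $n$-vertex graphs with independence number $k$ in which
every set of $C\sqrt{kn\log(2n/k)}$ vertices contains a maximum
independent set, and prove that this is optimal up to the absolute
constant $C$. Both results hold for all $k$ between
$\exp((\log\log n)^5)$ and $n$. Thus, in large graphs with independence
ratio $a\le 1/2$, the proportion of the vertices needed to hit all
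maximum independent sets is in the worst case
$1-\Theta(\sqrt{a\log(1/a)})$. It also follows that the $r$-color vertex
Folkman number of $K_k$ is $\Theta(kr^2\log r)$ for all $k\ge r\ge2$.
\end{abstract}

\section{Background and results}

Write $\alpha(G)$ for the independence number of a graph $G$, and $h(G)$
for the least size of a set of vertices meeting all its maximum
independent sets. The study of this parameter goes back to the following
conjecture of Bollob\'as, Erd\H{o}s and Tuza.

\begin{conj}[see \cite{Er}]
\label{cbet}
For fixed $a>0$, every $n$-vertex graph $G$ with $\alpha(G)\ge an$
satisfies $h(G)=o(n)$.
\end{conj}

A theorem of Hajnal \cite{Ha} gives $h(G)=1$ when $\alpha(G)>n/2$, and
Dong and Wu \cite{DW} proved that otherwise $h(G)\le n-2\alpha(G)+2$.
Alon \cite{Al} found graphs with $\alpha(G)>n/4$ and $h(G)>\sqrt n/2$.
Davis and OpenAI Codex raised the lower bound to
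$\Omega(n/\log^{75}n)$; see the account in \cite{Xu}. Very recently Xu
\cite{Xu} disproved the conjecture, by modifying a construction that he
credits to Shangguan, Gao and AI tools. He showed that for some small
$c>0$ there are arbitrarily large graphs with $\alpha(G),h(G)\ge cn$.

This leaves the problem of how large $h(G)$ can be for a given
independence number. We show that it can be nearly $n$, and determine
the order of the difference. Logarithms are natural unless a base is shown.

\begin{theo}
\label{tlow}
There is an absolute constant $C$ such that whenever
$C\log(2n/k)\le k\le n$, some $n$-vertex graph $G$ satisfies
$\alpha(G)=k$ and
$$h(G)\ge n-C\sqrt{kn\log(2n/k)}.$$
\end{theo}

\begin{theo}
\label{tup}
There is an absolute constant $c>0$ such that every graph $G$ on $n\ge3$
vertices with $\alpha(G)=k\ge\exp((\log\log n)^5)$ satisfies
$$h(G)\le n-c\sqrt{kn\log(2n/k)}.$$
\end{theo}

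In particular, for $0<\eps\le1/2$ and $n>n_0(\eps)$, the largest
independence number of an $n$-vertex graph with $h(G)\ge(1-\eps)n$ is
$\Theta(\eps^2n/\log(1/\eps))$.

Theorem \ref{tlow} uses four lemmas of \cite{Xu}, which we state in
Section \ref{sgood}. Theorem \ref{tup} does not depend on that paper.
The main difficulty in it is the logarithmic factor.

After complementation, the minimum of $n-h(G)$ over $n$-vertex graphs
with $\alpha(G)=k$ is the Erd\H{o}s--Rogers function $f_{k,k+1}(n)$, the
order of the largest $K_k$-free induced subgraph guaranteed in a
$K_{k+1}$-free graph on $n$ vertices. For fixed $k\ge 2$ this is
$\Theta_k(\sqrt{n\log n})$; see Morris, Sahasrabudhe and Verstra\"ete
\cite{MSV}. The two theorems give
$$f_{k,k+1}(n)=\Theta\big(\sqrt{kn\log(2n/k)}\big)
\qquad\mbox{for }\exp((\log\log n)^5)\le k\le n,$$
with absolute constants.

The vertex Folkman number $F(r,k)$ is the least order of a
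$K_{k+1}$-free graph in which every $r$-coloring of the vertices
produces a monochromatic $K_k$. Folkman \cite{Fo} proved that it is
finite, and H\`an, R\"odl and Szab\'o \cite{HRS} showed that it is
$O(k^2\log^2k)$ for fixed $r$.

\begin{coro}
\label{cfolk}
For all $k\ge r\ge2$ we have $F(r,k)=\Theta(kr^2\log r)$, with absolute
constants.
\end{coro}

Finally, a short argument improves the bound of Dong and Wu at every
fixed independence ratio below $1/2$.

\begin{prop}
\label{proot}
Fix $a\in(0,1/2)$. Every $n$-vertex graph $G$ with $\alpha(G)\ge an$
satisfies $h(G)\le(1-\sqrt{2a}+o(1))n$.
\end{prop}

\section{Proofs}

We write $N[u]$ and $N[J]$ for closed neighborhoods.

\subsection{The construction}

Call a graph $H$ {\em $d$-tight} if
$$|V(H)\setminus N[J]|\le d(\alpha(H)-|J|)
\qquad\mbox{for every independent set }J.$$
This condition comes from \cite{Xu}. It implies $|V(H)|\le d\alpha(H)$
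and is preserved by disjoint unions. Call $H$ {\em $d$-good} if it is
$d$-tight and $h(H)\ge\alpha(H)/d$.

\begin{prop}
\label{pgood}
There is an integer $d$ such that every positive integer is the
independence number of a $d$-good graph.
\end{prop}

We prove this in Section \ref{sgood}. To deduce Theorem \ref{tlow} we
place a random blow-up of a good graph on each line of a finite
geometry, as Dudek and R\"odl \cite{DR} did with complete multipartite
graphs. Independent sets within a line are bounded by the counting
argument of \cite{Xu}. For the other independent sets we use a theorem
of Sz\H{o}nyi \cite{Sz}: if $p$ is prime, then $s\le p$ points of
${\mathbb F}_p^2$ that are not all collinear determine at least $(s+3)/2$
directions.
\vspace{0.2cm}

\noindent
{\bf Proof of Theorem \ref{tlow}:}\,
Take $d$ from Proposition \ref{pgood} and put
$$\eps=\frac1{4d^2},\qquad
t=\Big\lceil\frac{8d}{\eps}\log\frac{2n}k\Big\rceil,\qquad
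b=\Big\lfloor\frac k{2t}\Big\rfloor .$$
For large $C$ the hypothesis ensures that $k$ is large and $k\ge2t$, so
$b\ge k/(4t)$. Also $(d+1)b\le\eps k/2$. We may assume $t\le n/k$, since
otherwise the assertion is trivial. Choose a prime $p$ with
$\sqrt{n/b}\le p\le2\sqrt{n/b}$. Then $t\le p\le4\sqrt{tn/k}$. Put
$$m=4d^2kp/\eps=O\big(\sqrt{kn\log(2n/k)}\big).$$
Again we may assume $m\le n$.

Write $k=da_1+(d+1)a_2$ with integers $a_1,a_2\ge k/(4d)$. Let $H$ be the
disjoint union of $d$-good graphs $H_1,H_2$ with $\alpha(H_i)=a_i$, so
that $h(H_i)\ge\eps k$. Give each vertex of $H_i$ its own $w_i$
{\em tokens}, where $w_1=d$ and $w_2=d+1$. There are at most $dk$ tokens.

Fix $t$ directions in ${\mathbb F}_p^2$, and consider only the $tp$ lines
in these directions. Replace each point by a {\em block} of $b$
pairwise nonadjacent vertices. Independently for each line and each
block on it, assign tokens to the vertices of the block one at a time.
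Each token is chosen uniformly among those whose owner in $H$ has not
yet been used for this line and block. Two vertices in different blocks
of a line are adjacent if their tokens for that line are equal or have
adjacent owners. Two blocks that share no line are joined completely.
Let $G$ be the subgraph induced on a fixed set of $n$ of these
$p^2b$ vertices.

Let $I$ be independent in $G$. The points whose blocks meet $I$
determine at most $t\le p$ directions. There are at most $p$ such
points, as any $p+1$ points determine all directions. If they are not
collinear, Sz\H{o}nyi's theorem gives $|I|\le2tb\le k$. Otherwise they lie
on one of our lines. Consider the owners of the tokens of $I$ for that
line, and let $J_i$ be the set of vertices of $H_i$ that occur in at
least two blocks. No owner that occurs is adjacent to a member of $J_i$,
since the two could be taken in different blocks. In particular $J_i$ is
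independent. Each member of $J_i$ occurs at most $w_i$ times, and every
other owner occurs at most once. Hence
$$|I|\le\sum_{i=1}^2\big(w_i|J_i|+d(a_i-|J_i|)\big)\le w_1a_1+w_2a_2=k.$$

Now fix a set $W$ of $m$ vertices. Suppose that on some line the
vertices of $W$ miss fewer than $\eps k$ tokens. Then each $H_i$ has a
maximum independent set none of whose tokens is missed. One vertex of
$W$ for each of these tokens forms an independent set of size $k$.

To bound the probability that there is no such line, specify a set of at
least $\eps k$ tokens for each line. This can be done in at most
$2^{dktp}$ ways. Each of the $tm$ tokens assigned to vertices of $W$ falls
in the set specified for its line with probability at least
$(\eps k-(d+1)b)/(dk)\ge\eps/(2d)$, whatever the earlier assignments were.
The probability in question is therefore at most
$$2^{dktp}e^{-\eps tm/(2d)}\le e^{-\eps tm/(4d)}<(en/k)^{-m}
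\le{n\choose m}^{-1}.$$
So for some outcome every $m$ vertices contain an independent set of
size $k$. Then $\alpha(G)=k$ and $h(G)>n-m$. \hfill $\Box$

\subsection{Good graphs}
\label{sgood}

Call a graph of order $b$ {\em $d$-robust} if deleting its vertices
independently with probability $1/d$ lowers the independence number with
probability at most $e^{-z}$, where $z=b\,2^{-(\log_2\log_2b)^2}$.
We use the following four results.

\begin{lemma}[\cite{Xu}, Lemmas 3.1, 2.1, 2.4 and 2.3]
\label{lxu}
\mbox{}
\begin{enumerate}
\item[(i)] For some $d_0$ there is a sequence of $d_0$-tight,
$d_0$-robust graphs whose orders $b_j$ tend to infinity and satisfy
$b_{j+1}=O(b_j^{1.01})$.

\item[(ii)] Fix $q\ge2$. For every large power of two $t$ there are an
integer $\nu_0$ with $2t\le\nu_0\le t^{O_q(\log\log t)}$, $t$ partitions of
$[\nu_0]$ into $q$-sets, and maps $c_1,\ldots,c_t:[\nu_0]\to{\mathbb Z}_{2q}$,
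such that for $i\ne j$ the maps $c_i,c_j$ agree at most once on each
part of partition $i$.

\item[(iii)] Let $q$ be large, $\lambda=q^{-1000}$ and $\nu\ge q^{2000}$.
Given at most $\nu$ partitions of $[\nu]$ into $q$-sets, one can designate
some elements as {\em guards}, each with a color in $[q^5]$ and a list of
other elements, so that the following holds for each partition.
Every union of parts of size at most $\lambda\nu/4$ is contained in a
union of parts $S$, of size at most $\lambda\nu$, that has a
{\em guarding}. This is a selection of distinct guards outside $S$, one
for each $x\in S$ and each color, having that color and listing $x$,
such that fewer than $q^2$ colors are {\em forbidden} at each element
outside $S$. A color is forbidden at an element if a selected guard of
that color lists it.

\item[(iv)] Suppose each member of a nonempty set of $r$-bit strings,
called {\em choices}, prescribes a label from a fixed alphabet at each of
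finitely many positions. Suppose that membership in the set and each
label are computable by circuits of size $O(r)$. For fixed $\eta\in(0,1]$
and any $B\ge r^5$ there is a graph with labeled vertices, partitioned
into cliques of bounded size called {\em slots}, $B$ at each position,
with these properties. For each choice, some independent set takes from
every slot a vertex with the prescribed label. In any independent set
the labels at each position agree, and a single choice prescribes the
labels at all positions where the set has at least $\eta B$ vertices.
\end{enumerate}
\end{lemma}

The bound on $b_{j+1}$ in (i) is read from the proof in \cite{Xu}: each
round of the recursion there multiplies the number $b$ of slots by at
most $3b^{1/100}$, and the order of the graph is $\Theta(b)$. Part (ii)
adapts a construction of Fischer et al.\ \cite{Fi}, and (iv) rests on
Dinur's assignment tester \cite{Di}.

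The construction and the probability estimate in the next lemma are
those of \cite[proof of Theorem 1.1]{Xu}. We add the parameter $\ell$
and the proof that the resulting graph is tight.

\begin{lemma}
\label{lboost}
For every $d$ and every $q\ge q_0(d)$ there is a $d'$ with the following
property. If $H$ is $d$-tight and $d$-robust and its order $b$ is large,
then for every integer $\ell\in[b^{0.001},b^{0.015}]$ there is a
$d'$-good graph with independence number $q\ell\alpha(H)$.
\end{lemma}

\noindent
{\bf Proof:}\,
Put $a=\alpha(H)$, and let $q>d$ be large enough for Lemma
\ref{lxu}(iii). Let $t$ be the least power of two that is at least
$(b/z)^2$. In (ii) we then have $\nu_0=b^{o(1)}$. By taking disjoint
copies we get $t$ partitions and maps as in (ii) on $\nu$ positions, where
$\nu\le q\ell\le3\nu/2$. Call the parts of partition $i$ the
{\em $i$-lines}, and fix guards as in (iii).

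A choice consists of an index $i$, a union $S$ of $i$-lines with
$|S|\le\lambda\nu$, a guarding of $S$, and the following further data.
Each position has a color, which is not forbidden if the position is
outside $S$. Each $i$-line has two {\em layers}, and exactly $\ell$ layers
are declared {\em used}. These include the first layer of each line
outside $S$, and no layer of a line in $S$. Any $i$, $S$ and guarding
extend to a choice. The label of a position $x$ records its color, the
value $c_i(x)$, which layers of its line are used, and whether it is a
selected guard. Choices can be encoded by $r=\nu^{10}$ bits, and checked
and labeled by $O(r)$ gates using direct comparisons and counts. As
$r^5\le b$, we may apply (iv) with $B=2b$ and $\eta=1/(8qd)$.

At each position put $b$ slots in each layer, and delete the vertices
whose label does not use their own layer. For each $j\le t$, each
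position and each layer, give these $b$ slots {\em $j$-indices} by an
independent random bijection to $V(H)$. Form $G$ by adding two kinds of
edges.
\begin{itemize}
\item A vertex labeled as a selected guard is joined to all vertices at
the positions on that guard's list whose label has the guard's
designated color.
\item Two vertices in the same layer at distinct positions $x,y$ of a
$j$-line are joined if their $j$-indices are adjacent in $H$ and their
labels record the values $c_j(x)$ and $c_j(y)$.
\end{itemize}

We first find independent sets of size $q\ell a$ that avoid any given
set $X$ of at most $\lambda\nu b/(16q^2d)$ slots. Call a position
{\em heavy} if more than $b/(2qd)$ of its slots are in $X$. At most
$\lambda\nu/(8q)$ positions are heavy. Call an $i$-line {\em spoiled} if,
in one of its layers, the $i$-indices of the slots in $X$ meet all
maximum independent sets of $H$. On a line with no heavy position these
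indices form a set of size at most $b/(2d)$, uniform given its size.
A ${\rm Bin}(b,1/d)$ variable is at least $b/(2d)$ with probability at
least $1/2$, so such a line is spoiled with probability at most $4e^{-z}$.
These events are independent over all $i$ and all $i$-lines. Since
$$2^{2\nu b}\,2^{\nu t}(4e^{-z})^{\lambda\nu t/(8q)}<1,$$
we can fix the indices so that for every $X$ there is an $i$ with at most
$\lambda\nu/(4q)$ spoiled $i$-lines.

By (iii) there is a choice with this $i$ in which $S$ contains all
spoiled lines. In each used layer pick a maximum independent set of $H$
avoiding the indices of $X$, and take the corresponding slots at all $q$
positions. From these slots take the vertices that (iv) provides for the
choice. They span no edge of the first kind, because their colors are
not forbidden. They span no edge of the second kind, by construction
for $j=i$ and by (ii) for $j\ne i$. This gives $q\ell a$ independent
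vertices outside $X$.

Now let $I$ be any independent set and put $R=V(G)\setminus N[I]$. We
claim that
\begin{equation}\label{etight}
\mbox{$R$ meets at most $8qd\,(q\ell a-|I|)$ slots.}
\end{equation}
This implies $\alpha(G)=q\ell a\le3\nu b/2$, and proves the lemma since
slots have bounded size.

Call a position {\em strong} if $I$ has at least $b/(4qd)$ vertices there,
and {\em weak} otherwise. A weak position contributes less than $a/(4q)$
to $|I|$. Fix a choice prescribing the labels of $I$ at all strong
positions. The vertices of $R$ at these positions have the prescribed
labels as well. So strong positions are outside $S$, and $I\cup R$ meets
them only in used layers.

Consider a used layer of a line with $s$ strong positions, and look only
at these positions. Let $J$ be the set of $i$-indices occupied by $I$ at
least twice. No vertex of $I\cup R$ has an index adjacent to a member of
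$J$. Thus $J$ is independent, and at most $d(a-|J|)$ other indices occur
in $I\cup R$. If $y$ slots with index in $J$ are unoccupied, then $I$ has
at most
$$s|J|-y+d(a-|J|)$$
vertices here. For $s<q$ this is at most $(q-1)a$. For $s=q$ the layer
falls short of $qa$ by at least $y+a-|J|$, while $R$ meets at most
$y+qd(a-|J|)$ of its slots. Such layers therefore satisfy their share of
(\ref{etight}).

Suppose $g$ lines outside $S$ contain a weak position. If $I\cup R$ has a
vertex at $x\in S$, then the guard selected for $x$ and the color of this
vertex must be weak. These guards are distinct, so $I\cup R$ meets at most
$qg$ positions of $S$. These positions and the weak positions outside $S$
contribute at most $2qg\cdot a/(4q)=ga/2$ to $|I|$. Hence $S$ and the $g$
lines together fall short of $qa$ per used layer by a total of at least
$ga/2$. They contain at most $4qgb\le8qd\cdot ga/2$ slots meeting $R$.
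This proves (\ref{etight}). \hfill $\Box$
\vspace{0.2cm}

\noindent
{\bf Proof of Proposition \ref{pgood}:}\,
Bounded independence numbers are supplied by edgeless graphs. Apply
Lemma \ref{lboost} to the graphs of Lemma \ref{lxu}(i). Since
$1.01\cdot1.001<1.015$, there is a $d_1$ such that every interval
$[y/2,y]$ with $y\ge1$ contains the independence number of a $d_1$-good
graph.

Next we build, for every large integer $u$, a $4d_1^2$-tight and
$4d_1^2$-robust graph with independence number exactly $u$. Put
$s=\lceil\log_2u\rceil+1$, and let $B$ be $d_1$-good with
$\beta=\alpha(B)\in[u/(4s^2),u/(2s^2)]$. Greedily write $u-s^2\beta$ as a
sum of independence numbers of at most $s$ graphs $M$ that are $d_1$-good.

For each such $M$ let $e\le s$ be the least nonnegative integer with
$2^e\alpha(M)\ge\beta$. Take the join of $2^e$ copies $M_\sigma$ of $M$,
indexed by $\sigma\in\{0,1\}^e$. For each $j\in[e]$ take the join of a
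pair $B_j^0,B_j^1$ of copies of $B$. Join $M_\sigma$ completely to
$B_j^{1-\sigma_j}$ for all $j$. The resulting graph $M^*$ has
independence number $\alpha(M)+e\beta$.

The graph $M^*$ is $4d_1$-tight. Indeed, fix an independent set $J$. In each
pair, the number of vertices outside $N[J]$ is at most $2d_1$ times the
amount by which $J$ falls short of $\beta$ there. If $J$ meets all pairs,
only one $M_\sigma$ can meet $J$ or the complement of $N[J]$, and we use
the tightness of $M$. Otherwise all the $M_\sigma$ together have at most
$2d_1\beta$ vertices, which we charge to a pair missed by $J$.

Take the disjoint union of the graphs $M^*$ and enough further copies of
$B$ to make the independence number $u$. Delete vertices with probability
$1/(4d_1^2)$. Except with probability $e^{-\Omega(u/\log^2u)}$, each copy
of $B$ and each of the joins of the $M_\sigma$ loses less than a
$d_1^{-2}$ fraction of its vertices. Then all copies of $B$, and at least
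one $M_\sigma$ in each join, keep their independence numbers, and so does
the whole graph. Its order is $\Theta(u)$, so it is robust as claimed.

Finally let $a$ be large. Fix distinct primes $q_1,q_2\ge q_0(4d_1^2)$, and
let $\ell_j=\Theta(a^{0.01})$ be a power of $q_j$. By coprimality we can
write $a=q_1\ell_1u_1+q_2\ell_2u_2$ with both summands at least $a/3$.
Apply Lemma \ref{lboost}, with $q_j$ and $\ell_j$, to the graph just built
for $u_j$. The disjoint union of the two resulting graphs has independence
number $a$ and is $d$-good for an absolute constant $d$. \hfill $\Box$

\subsection{Upper bounds}

For a weighting $x:V\to[0,1]$ write $x(Y)=\sum_{u\in Y}x(u)$. Let $A$ be
a large absolute constant, and for integers $i\ge1$ put
$$M_i=2^{i-4}k,\qquad \Lambda_i=Ai^3.$$
A set $Y$ has {\em rank} $i$ if $M_i/2<x(Y)\le M_i$. The next lemma finds
a sparse set that has little overlap with any of a given family of sets
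of small independence number. Its proof is a variant of the container
algorithm of Kleitman and Winston \cite{KW}.

\begin{lemma}
\label{lcont}
Let $k$ be large, let $m\ge k$, and suppose every $m$ vertices of
$G=(V,E)$ contain an independent $k$-set. Let $x:V\to[0,1]$ satisfy
$x(V)\ge2m$. Let ${\cal D}$ be a finite list of sets $D$, each with a number
$\delta_D>0$ such that $\alpha(G[D\cap{\rm supp}\,x])\le2\delta_Dk$. Then
there is a set $C$ of some rank $i\ge1$ such that
\begin{align}
x(C\cap D)&\le\Lambda_i\delta_D\,x(C)&&\mbox{for all }D\in{\cal D},
\label{eover}\\
x(C\cap N[u])&\le\Lambda_i\,x(C)/k&&\mbox{for all }u\in C.
\label{edeg}
\end{align}
\end{lemma}

\noindent
{\bf Proof:}\,
Suppose there is no such set, and fix orderings of $V$ and ${\cal D}$.
Given an independent $k$-set $I\subseteq{\rm supp}\,x$, start with $C=V$
and repeat the following while $x(C)>k/16$. Let $i$ be the rank of $C$.
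If (\ref{eover}) fails, remove from $C$ the first offending $D$.
Otherwise take the first $u$ violating (\ref{edeg}). If $u\notin I$,
remove $u$ from $C$. If $u\in I$, put it in a set $F_i$ and remove $N[u]$
from $C$.

The steps at rank $i$ remove total weight at most $M_i$. Hence
$|F_i|/k+\sum\delta_D\le2/\Lambda_i$, the sum being over the sets $D$
removed at that rank. These steps thus remove at most $4k/\Lambda_i$
vertices of $I$, and the final set $C$ contains at least $k/2$ vertices
of $I$. This final set is determined by $F=\bigcup_iF_i$ and is disjoint
from it. Denote it by $C_F$.

Each $F_i$ has size at most $f_i=2k/\Lambda_i$, and lies in a set of weight
at most $M_i$ that is determined by the $F_j$ with $j>i$. Summing over
all $F$ that can arise, we get for large $A$
$$\sum_F\prod_{u\in F}x(u)\le\prod_{i\ge1}\sum_{j\le f_i}\frac{M_i^j}{j!}
\le\prod_{i\ge1}\Big(\frac{eM_i}{f_i}\Big)^{f_i}
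=\exp\Big(\sum_{i\ge1}\frac{2k}{Ai^3}\log(e2^{i-5}Ai^3)\Big)\le e^{k/10}.$$
Let $W$ contain each $u$ independently with probability $x(u)$. For each
$F$, the event $|W\cap C_F|\ge k/2$ has probability at most
$(e/8)^{k/2}\le e^{-k/2}$ and is independent of the event $F\subseteq W$.
So $W$ contains an independent $k$-set with probability at most
$e^{-2k/5}$. But $|W|\ge m$ with probability at least $1/2$, a
contradiction. \hfill $\Box$
\vspace{0.2cm}

We prove Theorem \ref{tup} by applying the lemma repeatedly. Each time we
concentrate much of the weight of $C$ on a random subset of small
independence number, nearly preserving the expected weight of each
vertex. Random reweighting of this general kind is familiar from
Johansson's work on coloring (see \cite{MR}). The lemma allows the process
to continue until most of the weight is lost. On the other hand, we show
that it runs out of nonadjacent pairs long before that.
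\vspace{0.2cm}

\noindent
{\bf Proof of Theorem \ref{tup}:}\,
Let $\kappa>0$ be a small absolute constant. Since
$n-h(G)\ge k-1\ge k/2$, we may assume that $n/k$ is large in terms of
$\kappa$. Put
$$m=\big\lceil\sqrt{\kappa kn\log(n/k)}\big\rceil,\qquad
K=\frac{m^2}{kn},\qquad L=\log\frac n{8m}.$$
Then $L$ is large, $L\le\log n$, and $1\le K\le6\kappa L$. It suffices to
derive a contradiction from the assumption that every $m$ vertices
contain an independent $k$-set. Under this assumption the set
$Y_u=V\setminus N[u]$ has fewer than $m$ vertices for every $u$.

\smallskip\noindent
{\em The process.}
Each vertex has a weight $x(u)$, initially $e^{-L}$, and a {\em charge}
$\sigma(u)$, initially $0$. At the start $x(V)=8m$ and $x(Y_u)\le8Kk$.
While $x(V)\ge2m$ we perform the following round.

Apply Lemma \ref{lcont}, with ${\cal D}$ the list of sets treated in
earlier rounds, to get $C$ of rank $i$. Let $Q$ be a maximum independent
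set of $G[C]$, and put
$$S_u=N[u]\cap Q,\qquad D=\{u\in C:\ |S_u|\le2\Lambda_i\}.$$
Summing (\ref{edeg}) over $Q$ gives
$\sum_{u\in C}x(u)|S_u|\le\Lambda_ix(C)$, so
$x(D)\ge x(C)/2>M_i/4$. The set $D$ is the one treated in this round, and
we say it has {\em type} $i$.

We also give $D$ a {\em level} $s$. For each earlier set $E$ of type $i$ and
level $0$ let $\theta_E=x(D\cap E)/x(D)$. If $\sum_E\theta_E^2\le1/4$,
put $s=0$. Otherwise, as $\sum_{s\ge1}1/(8s^2)<1/4$, we can pick $s\ge1$
such that
\begin{equation}
\label{elevel}
\sum_{E:\ 2^{-s}<\theta_E\le2^{1-s}}\theta_E^2\ge\frac1{8s^2}.
\end{equation}
In this case we {\em attach} $D$ to each set $E$ in this sum. There are at
least $4^s/(32s^2)$ of them. In both cases put
$$\delta=\delta_D=\frac{4^{-s-3}}{2\Lambda_i},\qquad
\gamma=2\Lambda_i\log(1/\delta),$$
so that $1\le\gamma=O(i^4(s+1))$.

Let $J$ contain each vertex of $Q$ independently with probability
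$\delta$. For every $u\in D$, add $\gamma$ to $\sigma(u)$. If
$S_u\subseteq J$ and the new charge is at most $L$, multiply $x(u)$ by
$(1-1/L)\delta^{-|S_u|}$. Otherwise set $x(u)=0$. This ends the round.

Any independent set among the vertices $u\in D$ with $S_u\subseteq J$ is
disjoint from $Q\setminus J$ and has no neighbor in it. Since $Q$ is
maximum, such a set has size at most $|J|$. So if $|J|\le2\delta k$, then
$D$ satisfies the hypothesis of Lemma \ref{lcont} in all later rounds.
We always have $x(u)\le e^{\sigma(u)-L}$, and $x(u)=0$ if $\sigma(u)>L$.
Thus weights stay in $[0,1]$, a vertex of positive weight lies in at most
$L$ treated sets, and there are at most $n(L+1)\le n^2$ rounds. Each
$x(u)$ is a nonnegative supermartingale.

We shall {\em watch} certain sets: the sets $Y_u$ from the start, and
others, specified below, from just before the reweighting in the round in
which they are defined. There are at most $3n^4$ of them in all. The
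process {\em fails}, and stops at once, if $|J|>2\delta k$ in some round,
or if a watched set has gained weight more than $z=k/L^3$ since we began
to watch it.

\smallskip\noindent
{\em Failure has probability at most $1/n$.}
In every round $i=O(\log n)$, so $\Lambda_i\le k/8$. For $u\in C$,
(\ref{edeg}) then gives $M_i/4\le x(Y_u)\le9Kk$. Hence $2^i\le576K\le L$.
Also $\sum_E\theta_E\le L$, so (\ref{elevel}) gives $2^s\le L^2$.
Consequently $\delta\ge L^{-6}$ and $\gamma=O((\log L)^5)$. In fact
$\gamma=2\Lambda_i\log(1/\delta)=O((\log L)^4)$. By Chernoff's inequality,
the probability that $|J|>2\delta k$ in a given round is at most
$e^{-\delta k/3}\le n^{-10}$.

Fix a set $Y$, and let $\Delta$ be the change of $x(Y)$ in one round,
conditioned on the past. Then $\EE\Delta\le-x(Y\cap D)/L$. Changing whether
a vertex $v\in Q$ lies in $J$ alters $\Delta$ by at most
$c_v=e^\gamma x(Y\cap D\cap N[v])$. By (\ref{edeg}),
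$c_v\le e^\gamma\Lambda_iL$, and by the definition of $D$,
$\sum_vc_v\le2\Lambda_ie^\gamma x(Y\cap D)$. So
$\sum_vc_v^2\le B\,x(Y\cap D)$, where $B=\exp(O((\log L)^4))$ does not
depend on the round. With $\lambda=1/(BL)$, the bounded differences
estimate for the moment generating function yields
$$\EE e^{\lambda\Delta}\le
\exp\Big(\lambda\EE\Delta+\frac{\lambda^2}8\sum_vc_v^2\Big)\le1.$$
Therefore $e^{\lambda x(Y)}$ is a supermartingale. By the maximal
inequality, a watched set ever gains more than $z$ with probability at
most $e^{-\lambda z}=e^{-k/(BL^4)}\le n^{-10}$. Here we used the lower
bound on $k$. A union bound proves the claim.

\smallskip\noindent
{\em Rounds of level $0$.}
Let $T_{i,s}$ be the number of rounds of type $i$ and level $s$. For each
$u$ and $i$ we maintain a set $Y_{u,i}$, initially $Y_u$, and watch each
of its values. In a round of type $i$ and level $0$, call $u\in D$
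{\em useful} if $x(D\cap Y_{u,i})\ge x(D)/4$. For each useful $u$ we then
remove $D$ from $Y_{u,i}$. If $v\notin Y_{u,i}$ before this removal, then
$v\in N[u]$, or $u$ and $v$ lie in a common earlier set of type $i$ and
level $0$. Thus
$$\sum_{u\in D}x(u)\,x(D\cap Y_{u,i})\ge
x(D)^2\Big(1-\frac{2\Lambda_i}k-\sum_E\theta_E^2\Big)\ge\frac{x(D)^2}2,$$
and the useful vertices have total weight at least $x(D)/4\ge M_i/16$.

Each time $u$ is useful, $Y_{u,i}$ loses weight at least $M_i/16$. Since the
previous such time, or the start, it has gained at most $z\le M_i/32$. So
$u$ is useful in at most $256Kk/M_i=2^{12-i}K$ rounds of type $i$. Being
useful is decided before $J$ is drawn. By optional stopping, the expected
weight of $u$ at the $j$-th such round (taken as zero if there is none) is
at most $e^{-L}$. Summing over $j$ and $u$ gives
\begin{equation}
\label{ezero}
M_i\,\EE T_{i,0}\le16\cdot2^{12-i}K\cdot8m=2^{19-i}Km.
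\end{equation}

\smallskip\noindent
{\em Rounds of positive level.}
Let $E$ have type $i$ and level $0$, and let $2\le2^s\le L^2$. Let $U$ be
$E$ minus the sets of level $s$ attached to it so far, and watch each
value of $U$. Its first value has weight at most $M_i$ when it is defined.
Suppose $D$ of level $s$ is attached to $E$ after at most $2^{s+4}$ others
of that level. By (\ref{eover}), each of these others meets $D$ in weight
at most $4^{-s-3}x(D)$. Hence
$$x(D\cap U)\ge\big(2^{-s}-2^{s+4}4^{-s-3}\big)x(D)>2^{-s-3}M_i.$$
As $z\le2^{-s-4}M_i$, each such attachment brings a net decrease of more
than $2^{-s-4}M_i$ in $x(U)$. So at most $2^{s+4}$ sets of level $s$ are
attached to $E$. Counting attachments in two ways gives
\begin{equation}
\label{epos}
T_{i,s}\le2^{9-s}s^2\,T_{i,0}.
\end{equation}

\smallskip\noindent
{\em Conclusion.}
By (\ref{ezero}) and (\ref{epos}),
$$\EE\sum_{\rm rounds}\gamma\,x(D)\le
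O(Km)\sum_{i\ge1}\sum_{s\ge0}i^42^{-i}(s+1)^32^{-s}=O(Km),$$
where the constant does not depend on $\kappa$. Consider
$\Psi=\sum_ux(u)(1-\sigma(u)/L)$, which is initially $8m$. In each round
its conditional expected decrease is at most
$(\gamma+1)x(D)/L\le2\gamma x(D)/L$. Its final expectation is therefore at
least $8m-O(Km/L)\ge7m$, provided $\kappa$ is small. But
$\Psi\le x(V)\le n$, and unless the process fails it ends with $x(V)<2m$.
So the final expectation is at most $2m+1$, a contradiction.
\hfill $\Box$
\vspace{0.2cm}

The next proof uses Hajnal's theorem in the same way as Alon's bound for
regular graphs \cite{Al}. The theorem says that at least
$2\alpha(H)-|V(H)|$ vertices of any graph $H$ belong to all its maximum
independent sets.
\vspace{0.2cm}

\noindent
{\bf Proof of Proposition \ref{proot}:}\,
Fix $0<p<p'<\sqrt{2a}$, and suppose every $\lceil pn\rceil$ vertices contain
a maximum independent set. Then $U_v=\{v\}\cup(V\setminus N[v])$ has size
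at most $\lceil pn\rceil$ for every $v$. Random sampling gives a set $W$ of
size $(p'+o(1))n$ with $|W\cap U_v|\le(pp'+o(1))n$ for all $v$. As
$pp'<2a$, the maximum independent sets of $G$ inside $W\cap U_v$, if there
are any, have $\Omega(n)$ vertices in common. Some $O(\log n)$ vertices
meet these common parts for all $v$. Every maximum independent set lies in
some $U_v$, so deleting these vertices from $W$ leaves more than
$\lceil pn\rceil$ vertices containing no maximum independent set, a
contradiction. \hfill $\Box$

\subsection{Folkman numbers}

\noindent
{\bf Proof of Corollary \ref{cfolk}:}\,
By Folkman's theorem we may assume that $k$ is large. Let
$n=\lceil C'kr^2\log r\rceil$ with $C'$ a large constant. In the complement
of the graph of Theorem \ref{tlow} there is no $K_{k+1}$, and every set of at
least $n/r$ vertices contains a $K_k$. This gives the upper bound.

For the lower bound consider a $K_{k+1}$-free graph on $yk$ vertices in which
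every $r$-coloring has a monochromatic $K_k$. We may assume
$1\le y\le k^3$. Apply Theorem \ref{tup} to the complement to remove
$K_k$-free color classes one after another, stopping if what remains is
$K_k$-free. Reducing the number of vertices from at most $2^{j+1}k$ to at
most $2^jk$ takes $O(\sqrt{2^j/(j+1)})$ colors, and the last $k$ vertices
need at most two. Hence $r=O(\sqrt{y/\log(2y)})$, that is,
$y=\Omega(r^2\log r)$. \hfill $\Box$

\section{Remarks}
\begin{itemize}
\item
Let $\varphi(a)$ be the upper limit of $h(G)/n$ over $n$-vertex graphs with
$\alpha(G)\ge an$. We have determined $1-\varphi(a)$ up to a constant
factor, but not exactly. Theorem \ref{tlow} is informative only when $a$
is below an absolute constant. Near the other end, Proposition \ref{proot}
gives $\varphi(1/2-\eps)\le\eps+O(\eps^2)$, and we do not know the correct
order in $\eps$.
\item
It seems likely that $f_{k,k+1}(n)=\Theta(\sqrt{kn\log(2n/k)})$ holds with
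absolute constants for all $2\le k\le n$. Our construction needs
$k\ge C\log(2n/k)$ so that the blocks are nonempty. The proof of Theorem
\ref{tup} needs a somewhat larger $k$ to control the weights of the watched
sets.
\end{itemize}

\end{document}
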